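\documentclass{amsart}
\usepackage{amssymb}
\usepackage[left=3.2cm,right=3.2cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\bC}{\mathbf C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\coh}{coh}
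\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\id}{id}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\title[Triangulated categories without models]{Triangulated categories without models with prescribed semi-orthogonal components}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Triangulated category, model, semi-orthogonal decomposition}

\begin{document}
\begin{abstract}
We show that, over any field, the derived categories of any two DG-algebras with non-zero cohomology can be glued to a triangulated category which has no model, algebraic or topological. For bounded derived categories of smooth projective varieties, other than points and curves of genus at most one, we obtain proper examples. We also find the exact range of the construction of Rizzardo and Van den Bergh: the functor which they glue for $n\ge 14$ can be glued if and only if $n\ge 4$.
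\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main results}
The first triangulated categories without a model were found by Muro, Schwede and Strickland \cite{MSS}. The first ones which are linear over a field are due to Rizzardo and Van den Bergh \cite{RVdB}, and we begin by recalling their theorem.

Let $R=k[x_1,\dots,x_n]$ with $n\ge 3$ and let $K$ be its field of fractions. A class $\eta\in\HH^n(R,R)$ defines an $A_\infty$-algebra $R_\eta=R\oplus R\varepsilon$ with $|\varepsilon|=2-n$, $\varepsilon^2=0$ and $m_n=\varepsilon\eta$. Localization gives an exact functor
\begin{equation}\label{eq:f}
f:D(K)\to D(R_\eta),\qquad K\mapsto K_\eta .
\end{equation}
Assume that $n\ge 14$, that $\eta\neq0$, and that $k$ has characteristic zero or is infinite of characteristic $>n$. By \cite[Theorem 1.1]{RVdB} there is then a triangulated category $\langle D(K),D(R_\eta)\rangle$ which has no $k$-linear $A_\infty$-enhancement. It is obtained by gluing along $f$.

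Other examples have appeared since. Over any algebraically closed field D\'iaz Cabrera and Muro \cite{DM} constructed a finite category without a model, for which He and Le \cite{HL} proved the octahedral axiom. Zhang \cite{Zhang} gave examples, over any non-zero commutative ring, which are unions of algebraic subcategories. Like the example in \cite{RVdB}, these are built from specially chosen algebras or categories.

Our first result is that the components need not be special in any way. Below $k$ is an arbitrary field, and a \emph{model} is any stable $\infty$-category with the given homotopy category. So a category without a model is neither algebraic nor topological.

\begin{theorem}[see \S\ref{sec:any}]\label{thm:any}
Let $\Lambda$, $\Gamma$ be $A_\infty$-algebras over $k$ with non-zero cohomology. Then there is a $k$-linear triangulated category with arbitrary coproducts which has a semi-orthogonal decomposition $\langle D(\Lambda),D(\Gamma)\rangle$ and which has no model.
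\end{theorem}

Both components obviously have to be non-zero. The case $(\Lambda,\Gamma)=(K,R_\eta)$ is \cite[Theorem 1.1]{RVdB} with all restrictions on $n$, $\eta$ and $k$ removed, and with topological models excluded as well. One may even take $\Lambda=\Gamma=k$.

The gluing in Theorem \ref{thm:any} is not along \eqref{eq:f}. For that particular functor we determine the optimal bound.

\begin{theorem}[see \S\ref{sec:sharp}]\label{thm:sharp}
Let $n\ge3$ and $\eta\ne0$. A triangulated gluing of $D(K)$ and $D(R_\eta)$ along $f$ exists if and only if $n\ge4$. No such gluing has a model.
\end{theorem}

In particular there are exact functors between derived categories which cannot be glued at all. Our third result shows that large categories are not needed. A $k$-linear triangulated category is \emph{proper} if $\bigoplus_i\Hom(X,\Sigma^iY)$ is finite dimensional for all $X,Y$.

\begin{theorem}[see \S\ref{sec:proper}]\label{thm:proper}
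Let $X$, $Y$ be smooth projective geometrically connected varieties over $k$, neither of which is a point or a curve of genus $\le1$. Then there is a proper $k$-linear triangulated category $\langle D^b(\coh X),D^b(\coh Y)\rangle$ without a model. There is also a proper $k$-linear triangulated category without a model which has a full exceptional collection of length four.
\end{theorem}

We do not know whether the excluded varieties admit proper gluings without a model, nor whether four can be lowered.

\subsection{Twisting the composition}
In \cite{RVdB} the triangulated structure comes from a theory of pre-triangulated $A_n$-categories, which accounts for the number $14$. We use a more elementary device. A diagram of vector spaces of the kind which occurs in Verdier's axioms can be lifted through any square-zero extension of the category of vector spaces. As a consequence, if $F$ is a homological functor from a triangulated category to vector spaces and $c$ is a Hochschild $2$-cocycle on vector spaces, then a new composition of the form
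\[
g*f=gf+\rho(c(Fg,Ff))
\]
again defines a triangulated category, provided that $F\rho=0$ (Theorem \ref{thm:twist}). No condition is imposed on $c$.

\subsection{The counterexamples}
A model does impose a condition. If a gluing has a model, then its composition law records a differential $d_2$ in a spectral sequence (\S\ref{sec:obs}), and $d_2d_2=0$. To prove Theorems \ref{thm:any} and \ref{thm:proper} we twist an ordinary DG-gluing in such a way that this identity fails. The twist changes neither the components nor the bimodule which connects them. Hence, in contrast with \cite{RVdB}, the gluing data of these examples do lift to the DG-level. The simplest instance, in \S\ref{sec:fields}, is generated by two objects with endomorphism field $k(x_1,\dots,x_4)$.

\section{Acknowledgement}
Several ideas are borrowed. According to \cite{RVdB}, the suggestion to look for categories without models among gluings goes back to Bondal and Orlov. Hochschild classes of function fields, and their detection by Koszul complexes, are taken from \cite{RVdB}. Two copies of a field are glued in \cite{RSVdB} to produce non-unique enhancements. Mitchell's theorem on the ordinal $\omega_3$ is used in \cite{Zhang}, in a different construction. The class in \S\ref{sec:obs} is that of a linear extension in the sense of \cite{BW}, Lemma \ref{lem:nonreal} is a realizability obstruction in the style of \cite{BKS}, and Lemma \ref{lem:wild} uses Ringel's simplification \cite{Ringel}.

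\section{Notation and conventions}\label{sec:conv}
Constructions are $k$-linear, but models are not required to be. We enlarge the universe when necessary. After replacing a triangulated category by an equivalent one, we assume that $\Sigma$ is an automorphism which acts freely on objects. Choices can then be made compatibly with $\Sigma$.

For an additive category $\cP$ we write $\cP^\ZZ$ for the category of graded objects and degree zero maps, with its shift $\Sigma$. A homological functor $F^0$ with values in an abelian category $\cS$ is identified with the functor $F=(F^0\Sigma^i)_i$ with values in $\cS^\ZZ$.

As in \cite{RVdB}, a \emph{gluing} is a semi-orthogonal decomposition $\cT=\langle\cA,\cB\rangle$ with $\cT(\cB,\cA)=0$. Every object $X$ lies in a functorial distinguished triangle
\begin{equation}\label{eq:dec}
a_X\xrightarrow{\delta_X}b_X\xrightarrow{\iota_X}X\xrightarrow{\pi_X}\Sigma a_X,\qquad a_X\in\cA,\quad b_X\in\cB .
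\end{equation}
The \emph{bimodule} of the gluing is $M(a,b)=\cT(a,b)$, and we put $M_p(a,b)=M(\Sigma^pa,b)$. The gluing is \emph{along} an exact functor $f:\cA\to\cB$ if $M(a,b)\cong\cB(fa,b)$, naturally and compatibly with $\Sigma$.

If $\fa$, $\fb$ are pre-triangulated DG-categories and $\fm(a,b)$ is a DG-bimodule, then the \emph{DG-gluing} along $\fm$ is the homotopy category of the pre-triangulated hull of the triangular DG-category formed by $\fa,\fm,\fb$. It is a gluing of $H^0\fa$ and $H^0\fb$ with bimodule $H^0\fm$.

\begin{lemma}\label{lem:coprod}
If $\cA$ and $\cB$ have coproducts and each $M(-,b)$ sends coproducts to products, then $\cT$ has coproducts and both inclusions preserve them.
\end{lemma}
\begin{proof}
A coproduct in $\cA$ or $\cB$ has the universal property with respect to targets in $\cA$ and in $\cB$, hence with respect to all targets by \eqref{eq:dec}. By TR3 and the five lemma, the cone of $\bigoplus\delta_{X_j}$ is then a coproduct of the $X_j$.
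\end{proof}

\section{Preliminaries on square-zero extensions}
\subsection{Lifting diagrams}
Let $\cS$ be equivalent to the category of vector spaces over an extension field of $k$. Let $\cP\to\cS$ be a \emph{square-zero extension}: a full $k$-linear functor which is the identity on objects and whose kernel $\cN$ satisfies $\cN^2=0$. Such an extension is given by an $\cS$-bimodule $\cN$ and a normalized Hochschild $2$-cocycle $c$. The morphisms of $\cP$ are pairs, and
\begin{equation}\label{eq:ext}
(g,y)(f,x)=(gf,\,gx+yf+c(g,f)).
\end{equation}
The category $\cP$ is additive, and every lift of an isomorphism is an isomorphism.

A morphism $\varphi$ is \emph{regular} if $\varphi\varphi^*\varphi=\varphi$ for some $\varphi^*$. A composable pair $(\varphi,\chi)$ is \emph{regular} if $\varphi$, $\chi$ and $\chi\varphi$ are regular. A triangle in $\cP^\ZZ$ or $\cS^\ZZ$ is \emph{split} if the associated long sequence is a contractible complex. In $\cS^\ZZ$ this means that the sequence is exact. The morphisms in a split triangle are regular, and we denote the components of a contraction by stars.

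\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item A complex in $\cP$ whose image in $\cS$ is exact is contractible.
\item Every composable pair in $\cS^\ZZ$ lifts to a regular pair.
\item If $\varphi,\varphi'$ are regular and $w\varphi-\varphi'u$ lies in $\cN^\ZZ$, then it equals $y\varphi-\varphi'x$ for some $x,y$ in $\cN^\ZZ$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $h$ lifts a contraction, then $dh+hd$ is a null-homotopic automorphism.

(2) A diagram $V\to V'\to V''$ of vector spaces is isomorphic to a finite direct sum of diagrams whose maps are identities or zero. Form this direct sum in $\cP$ and lift the isomorphism.

(3) The element $j=w\varphi-\varphi'u$ satisfies $(1-\varphi'\varphi'^*)j(1-\varphi^*\varphi)=0$. Take $y=j\varphi^*$ and $x=-\varphi'^*j(1-\varphi^*\varphi)$.
\end{proof}

By an \emph{octahedron} on a composable pair $(f,g)$ we mean four triangles
\begin{equation}\label{eq:oct}
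(f,i,\partial),\qquad(gf,j,\partial'),\qquad(g,l,\partial''),\qquad(u,v,(\Sigma i)\partial'')
\end{equation}
such that $(1,g,u)$ is a morphism from the first to the second and $(f,1,v)$ is a morphism from the second to the third.

\begin{lemma}\label{lem:lift}
\begin{enumerate}
\item A split triangle in $\cS^\ZZ$ lifts to a split triangle in $\cP^\ZZ$. Its first morphism may be any prescribed regular lift.
\item Consider two split triangles in $\cP^\ZZ$ and a commutative square $(u,w)$ between their first morphisms. Every completion of its image to a morphism of triangles in $\cS^\ZZ$ lifts to a completion of $(u,w)$.
\item An octahedron of split triangles in $\cS^\ZZ$ lifts to one in $\cP^\ZZ$, on any prescribed regular lift of its base.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) An exact complex in $\cS$ is a sum of pieces $V\xrightarrow{1}V$, so some split lift exists. Let $\varphi_0$ be its first morphism and let $\varphi$ be the prescribed one. Lemma \ref{lem:basic}(3) gives $(1-y)\varphi=\varphi_0(1-x)$. Transport the lift along the automorphisms $1-x$ and $1-y$.

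(2) A chain map between contractible complexes is null-homotopic. Lifting a null-homotopy, we get a morphism of triangles $(u_0,w_0,z_0)$ which lifts the given one. After subtracting it, we have to complete a square $(u,w)$ in $\cN^\ZZ$ by a morphism in $\cN^\ZZ$. If the triangles are $(\varphi,\chi,\omega)$ and $(\varphi',\chi',\omega')$, then $\chi'w\chi^*+\omega'^*(\Sigma u)\omega$ is such a completion.

(3) Lift the first three triangles in \eqref{eq:oct} by (1), and lift $u$ and $v$ by (2). We use the same letters for the lifts. Then $vu$ lies in $\cN^\ZZ$, and
\[
vui=vjg=lg=0,\qquad \partial''vu=(\Sigma f)\partial'u=(\Sigma f)\partial=0 .
\]
Since $ii^*+\partial^*\partial=1$ and $ll^*+\partial''^*\partial''=1$, we get $vu=ly\partial$ with $y=l^*vu\partial^*$ in $\cN^\ZZ$. Replace $v$ by $v-ly\partial'$. Then $(f,1,v)$ is still a morphism of triangles, and now $vu=0$. The other two composites in the fourth triangle are $(\Sigma i)\partial''v=\Sigma(if)\partial'=0$ and $\Sigma(ui)\partial''=\Sigma(jg)\partial''=0$. So this triangle is split by Lemma \ref{lem:basic}(1).
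\end{proof}

\subsection{Triangulated quotients}
\begin{proposition}\label{prop:quot}
Let $\cE$ be an additive category with an automorphism $\Sigma$, and let $q:\cE\to\cP^\ZZ$ be an additive functor which commutes with $\Sigma$. Assume we are given a class of ``admissible'' triangles in $\cE$, which are sent to split triangles by $q$, such that:
\begin{enumerate}
\item[(a)] the class contains the triangles $X\xrightarrow{1}X\to0\to\Sigma X$ and is closed under isomorphisms and under rotation in both directions;
\item[(b)] it satisfies TR3;
\item[(c)] every composable pair with regular image under $q$ is the base of an octahedron of admissible triangles.
\end{enumerate}
Let $\cJ=\Sigma\cJ$ be an ideal in $\cE$ such that $q$ maps each $\cJ(X,Y)$ bijectively onto $\cN^\ZZ(qX,qY)$. Then $\cE/\cJ$ is triangulated. Its distinguished triangles are those isomorphic to images of admissible triangles.
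\end{proposition}
\begin{proof}
A morphism of $\cE/\cJ$ has an image in $\cS^\ZZ$, and every lift of that image to $\cP^\ZZ$ comes from a lift of the morphism to $\cE$. By Lemma \ref{lem:basic}(2) and (c), every composable pair in $\cE/\cJ$ is therefore the base of an octahedron of distinguished triangles. In particular cones exist, so TR1 and TR2 follow from (a).

For TR3 let $f,f'$ be the first morphisms of two admissible triangles, and let $u,w$ be morphisms in $\cE$ with $wf-f'u\in\cJ$. By Lemma \ref{lem:basic}(3) there are $x,y\in\cJ$ such that $wf-f'u$ and $yf-f'x$ have the same image under $q$. Both lie in $\cJ$, so they are equal. Thus $(u-x,w-y)$ is a commutative square in $\cE$, and (b) completes it.

By TR1--TR3 a distinguished triangle is determined up to isomorphism by its first morphism. So the existence of one octahedron on each composable pair gives TR4.
\end{proof}

\section{Twisting triangulated categories}
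\subsection{The general construction}
We keep $\cS$, $\cN$, $c$ and $\cP$ as above. The cocycle $c$ is applied degreewise to graded objects.

\begin{theorem}\label{thm:twist}
Let $\cT$ be a $k$-linear triangulated category and let $F:\cT\to\cS^\ZZ$ be homological. Let $\rho:\cN^\ZZ(FX,FY)\to\cT(X,Y)$ be a morphism of $\cT$-bimodules which commutes with $\Sigma$ and satisfies $F\rho=0$. Define $\cT^\rho$ to have the objects, morphisms and shift of $\cT$, and the composition
\[
g*f=gf+\rho(c(Fg,Ff)).
\]
Then $\cT^\rho$ is a $k$-linear triangulated category. Up to isomorphism its distinguished triangles are the $(f_i+\rho x_i)_{i=1,2,3}$ for which $(f_i)_i$ is distinguished in $\cT$ and $(Ff_i,x_i)_i$ is split in $\cP^\ZZ$.
\end{theorem}
\begin{proof}
Let $\cE=\cT\times_{\cS^\ZZ}\cP^\ZZ$, with second projection $q$. Its morphisms are pairs $(f,x)$ with $f$ in $\cT$ and $x$ in $\cN^\ZZ$. Call a triangle admissible if it is distinguished in $\cT$ and split in $\cP^\ZZ$. Condition (a) of Proposition \ref{prop:quot} is clear. Conditions (b) and (c) follow from TR3 and TR4 for $\cT$ and Lemma \ref{lem:lift}(2,3).

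We have $\rho(y)\rho(x)=\rho(y\cdot F\rho(x))=0$. Hence by \eqref{eq:ext} the surjection $(f,x)\mapsto f+\rho x$ takes the composition of $\cE$ to $*$. Its kernel $\cJ=\{(-\rho x,x)\}$ is thus an ideal as in Proposition \ref{prop:quot}, and $\cE/\cJ=\cT^\rho$.
\end{proof}

\subsection{Twisting a gluing}\label{sec:twistglue}
Let $\cT=\langle\cA,\cB\rangle$ have bimodule $M$ and let $G:\cB\to\cS^\ZZ$ be homological. Suppose we are given bilinear maps
\[
\mu:\cN^\ZZ(Gb,Gb')\times M(a,b)\to M_1(a,b')
\]
which are natural in $a$ and $b'$, satisfy $\mu(x\cdot Gw,\delta)=\mu(x,w\delta)$, and commute with $\Sigma$ up to a fixed sign. In our applications $\mu$ comes from a homogeneous map of graded bimodules, so that these conditions hold. In the notation of \eqref{eq:dec} put $FX=Gb_X$ and
\begin{equation}\label{eq:rho}
\rho(x)=\iota_Y\circ\mu(x,\delta_X)\circ\pi_X\qquad\text{for }x\in\cN^\ZZ(FX,FY).
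\end{equation}
This is a morphism of bimodules because \eqref{eq:dec} is functorial. Since $F$ vanishes on $\cA$ we have $F\rho=0$. Moreover $\rho$ either commutes or anti-commutes with $\Sigma$. In the second case we tacitly precompose $\mu$ with $(x^i)_i\mapsto((-1)^ix^i)_i$, which does not affect the component $x^0$. Now Theorem \ref{thm:twist} applies, and we write $\cT^\mu$ for $\cT^\rho$.

\begin{corollary}\label{cor:glue}
The category $\cT^\mu$ is a gluing of $\cA$ and $\cB$ with bimodule $M$. Every distinguished triangle $a\to b\to X\to\Sigma a$ of $\cT$ with $a\in\cA$, $b\in\cB$ is distinguished in $\cT^\mu$.
\end{corollary}
\begin{proof}
The map \eqref{eq:rho} is zero if $X$ lies in $\cA$ or $\cB$. So the categories $\cA$, $\cB$ and the bimodule $M$ are unchanged, and the two inclusions are exact by Lemma \ref{lem:lift}(1). The image under $F$ of a triangle as in the statement is $0\to Gb\xrightarrow{\cong}FX\to0$, so its lift with all $x_i=0$ is split.
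\end{proof}

\section{An obstruction against models}\label{sec:obs}
\subsection{Cones of natural transformations}
Let $I$ be a small category. For a functor $E$ from $I^\circ\times I$ to abelian groups, $H^s(I,E)$ denotes the cohomology of the standard complex with terms $\prod_{i_0\to\dots\to i_s}E(i_0,i_s)$. We write cup products as juxtaposition. A diagram $U:I\to\cT$ is \emph{discrete} if $\cT(\Sigma^pU_i,U_j)=0$ for all $i,j$ and all $p>0$.

Let $\cT=\langle\cA,\cB\rangle$, and let $U:I\to\cA$ and $V:I\to\cB$ be diagrams. An element $\delta\in H^0(I,M_p(U,V))$ is a natural transformation $\Sigma^pU\to V$. Choose distinguished triangles
\[
\Sigma^pU_i\xrightarrow{\delta_i}V_i\xrightarrow{\iota}X_i\xrightarrow{\pi}\Sigma^{p+1}U_i ,
\]
and for each $\gamma:i\to j$ choose $x_\gamma:X_i\to X_j$ completing $(\Sigma^pU\gamma,V\gamma)$ to a morphism of triangles. The long exact sequences, together with $\cT(\cB,\cA)=0$, give two facts. Two completions differ by $\iota z\pi$ with $z\in M_{p+1}(U_i,V_j)$. Furthermore
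\begin{equation}\label{eq:indet}
\iota z\pi=0\iff z\in\delta_j\circ\cT(\Sigma^{p+1}U_i,\Sigma^pU_j)+\cT(\Sigma V_i,V_j)\circ\Sigma\delta_i .
\end{equation}
So there is a $2$-cochain $z$ with values in $M_{p+1}(U,V)$ such that
\begin{equation}\label{eq:z}
x_{\gamma'}x_\gamma-x_{\gamma'\gamma}=\iota\, z(\gamma',\gamma)\,\pi .
\end{equation}
We use this cochain in two situations.
\begin{enumerate}
\item[(i)] $U$ and $V$ are discrete. We let $\lambda$ be the identity of $M$.
\item[(ii)] $M=M'\oplus M''$ as a bimodule, compatibly with $\Sigma$, and $\delta$ has values in $M'$. We let $\lambda$ be the projection onto $M''$.
\end{enumerate}
In both cases $\lambda$ kills the subgroup in \eqref{eq:indet}. Associativity then shows that $\lambda z$ is a cocycle, and different choices change it by a coboundary. We denote its class by $o_\lambda(\delta)$, and simply by $o(\delta)$ in case (i). It depends only on the triangulated category $\cT$.

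\begin{lemma}\label{lem:change}
Passing from $\cT$ to $\cT^\mu$ adds to $o_\lambda(\delta)$ the class of the cocycle
\[
(i\xrightarrow{\gamma}j\xrightarrow{\gamma'}l)\ \longmapsto\ \lambda\mu\bigl(c(GV\gamma',GV\gamma),\delta_i\bigr).
\]
\end{lemma}
\begin{proof}
By Corollary \ref{cor:glue} we may keep the triangles. A composite is unchanged if its source lies in $\cB$ or if $F$ kills one of its factors. So we may also keep the $x_\gamma$, and $\iota*z*\pi=\iota z\pi$. Now apply \eqref{eq:rho} to $x_{\gamma'}*x_\gamma$.
\end{proof}

\subsection{Comparison with a model}
Let $\bC$ be a model of $\cT$, and consider diagrams $I\to\cT$ equipped with lifts to functors $I\to\bC$. The mapping spectrum between two such lifts is the totalization of the cosimplicial spectrum $\prod_{i_0\to\dots\to i_s}\operatorname{map}(U_{i_0},V_{i_s})$. Its Bousfield--Kan spectral sequence has differentials
\[
d_2:H^s(I,\cT(\Sigma^pU,V))\to H^{s+2}(I,\cT(\Sigma^{p+1}U,V)).
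\]
We do not need convergence. We use that $d_2d_2=0$, and that $d_2$ satisfies the Leibniz rule for the cup products induced by composition (see \cite{BK} for such pairings). For a DG-gluing along $\fm$, with $U$ in $\cA$ and $V$ in $\cB$, this is the hypercohomology spectral sequence of the complex of $kI$-bimodules $\fm(U,V)$. In particular it is natural in $\fm$.

\begin{lemma}\label{lem:d2}
If $U$ and $V$ lift to $\bC$, then $\lambda d_2\delta=\pm o_\lambda(\delta)$ in both cases \textup{(i)} and \textup{(ii)}.
\end{lemma}
\begin{proof}
Represent the $\delta_i$ by maps in $\bC$, and choose for each $\gamma$ a homotopy $h_\gamma$ in the naturality square. The lifts of $U$ and $V$ allow us to paste $h_\gamma$ and $h_{\gamma'}$. The result differs from $h_{\gamma'\gamma}$ by an element $z(\gamma',\gamma)$ of $\pi_1\operatorname{map}(\Sigma^pU_i,V_l)=M_{p+1}(U_i,V_l)$. By the construction of the spectral sequence, $z$ represents $\pm d_2\delta$.

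Take for $X_i$ the cofibre of $\delta_i$ and for $x_\gamma$ the map induced by $h_\gamma$. Altering the homotopy in a square by $z$ alters the induced map of cofibres by $\pm\iota z\pi$. So \eqref{eq:z} holds for $\pm z$.
\end{proof}

\begin{corollary}\label{cor:crit}
Let $U$, $V$ be discrete, let $\delta_p\in H^0(I,M_p(U,V))$ for $p=0,1$, and let $\alpha\in H^2(I,\ZZ)$. If $o(\delta_0)=\pm\delta_1\alpha$ and $o(\delta_1)\alpha\ne0$, then $\cT$ has no model.
\end{corollary}
\begin{proof}
In a model the mapping spaces between the $U_i$ are discrete. So $U$ lifts, and likewise $V$. View $\alpha$ as a class in $H^2(I,\cT(U,U))$. Then $d_2\alpha=0$ because $\cT(\Sigma U,U)=0$. Hence $0=d_2d_2\delta_0=\pm d_2(\delta_1\alpha)=\pm o(\delta_1)\alpha$.
\end{proof}

\section{Triangulated categories without models}
\subsection{Arbitrary components}\label{sec:any}
In this subsection $I$ is the opposite of the ordinal $\omega_3$, so that diagrams are inverse systems. By Mitchell's theorem \cite{Mitchell}, on inverse systems of $k$-vector spaces indexed by $\omega_3$ the functor $\varprojlim^5$ is zero and the functor $\varprojlim^4$ is not. Choose $N$ with $\varprojlim^4N\ne0$ and put $W_\beta=\bigoplus_{\gamma\ge\beta}N_\gamma$. Since $W$ surjects onto $N$ we have
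\[
\varprojlim\nolimits^4W\ne0 .
\]
Choosing bases of the $N_\gamma$ exhibits $W$ as the linearization of a diagram of sets.

Consider the category of $k$-linear functors $\Vect_k\to\Vect_k$. In it $\Ext^*(G,G')$ is the Hochschild cohomology of $\Vect_k$ with coefficients in $\Hom_k(G-,G'-)$.

\begin{lemma}\label{lem:functors}
There are functors $G_0,G_1,G_2$, classes $c_r\in\Ext^2(G_r,G_{r+1})$ for $r=0,1$, and an element $w\in\varprojlim G_0W$, such that $c_1c_0w\ne0$ in $\varprojlim^4G_2W$. Here the $c_r$ are restricted to $I$ along $W$.
\end{lemma}
\begin{proof}
Put $G_0=\varinjlim_\beta\Hom_k(W_\beta,-)$. Filtered colimits are exact, so the standard complex
\[
P_s=\bigoplus_{i_0\to\dots\to i_s}\Hom_k(W_{i_s},-)
\]
is a projective resolution of $G_0$. Hence $\Ext^s(G_0,G)\cong\varprojlim^sGW$ for all $G$. Let $w$ correspond to the identity of $G_0$. The maps $\Ext^s(G_0,G)\to\varprojlim^sGW$, $e\mapsto ew$, form a morphism of effaceable $\delta$-functors. It is bijective for $s=0$, hence for all $s$.

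Put $G_1=\im(P_2\to P_1)$ and $G_2=\im(P_4\to P_3)$, and let $c_r$ be the class of
\[
0\to G_{r+1}\to P_{2r+1}\to P_{2r}\to G_r\to0 .
\]
Every element of $\Ext^4(G_0,G)$ is a pushout of $c_1c_0$. As $\Ext^4(G_0,\id)\cong\varprojlim^4W\ne0$, we conclude that $c_1c_0\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:any}]
We may assume that $\Lambda$ and $\Gamma$ are DG-algebras. Let $\fa$, $\fb$ be their categories of semi-free DG-modules. Applied degreewise, $G_r$ is a DG-functor on complexes of vector spaces which commutes with cohomology. Let $\cT$ be the DG-gluing along
\[
\fm(a,b)=\bigoplus_{r=0}^2\Hom_k(a,\Sigma^rG_rb).
\]
Its bimodule is $M=\bigoplus_rM^{(r)}$, where $M^{(r)}(a,b)$ consists of the degree zero $k$-linear maps $H^*a\to\Sigma^rG_rH^*b$.

We apply \S\ref{sec:twistglue} with $\cS=\Vect_k$, with the homological functor $H^*$ on $D(\Gamma)$, and with
\[
\cN=\Hom_k(G_0-,G_1-)\oplus\Hom_k(G_1-,G_2-).
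\]
For $c$ we take normalized cocycles representing $(c_0,c_1)$, and we put
\begin{equation}\label{eq:mu}
\mu\bigl((x_0,x_1),(\delta^{(0)},\delta^{(1)},\delta^{(2)})\bigr)=(0,\,x_0\delta^{(0)},\,x_1\delta^{(1)}).
\end{equation}
By Corollary \ref{cor:glue} and Lemma \ref{lem:coprod}, both $\cT$ and $\cT^\mu$ are gluings of $D(\Lambda)$ and $D(\Gamma)$ with arbitrary coproducts. We show that $\cT^\mu$ has no model.

We use three diagrams. Let $U$ be constant with value $\Lambda$, and let $V=W\otimes_k\Gamma$. Let $Q_\bullet\to\ZZ$ be the bar resolution of the constant diagram by free diagrams. Put $Z=\ker(Q_1\to Q_0)$, a diagram of free abelian groups, and $U'=Z\otimes_\ZZ\Lambda$. A $2$-cocycle with values in a diagram of abelian groups is the same as a morphism from $Z$ to that diagram. So the tautological cocycle defines $\alpha\in H^2(I,\cA(U,U'))$, and
\begin{equation}\label{eq:surj}
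H^0(I,M^{(r)}_p(U',V))\to H^2(I,M^{(r)}_p(U,V)),\qquad\delta'\mapsto\delta'\alpha,
\end{equation}
is surjective.

These diagrams lift to every model of $\cT$ or $\cT^\mu$. Indeed, a model has coproducts because its homotopy category does, and $U$ and $V$ are obtained by taking coproducts of a fixed object over diagrams of sets. The diagram $U'$ is obtained from $U$ by twice taking the fibre of an objectwise split epimorphism from a free diagram, and maps out of free diagrams lift to the model.

Let $\lambda_r$ be the projection onto $M^{(r)}$. Let $\delta'$ be a natural transformation from a shift of $U$ or $U'$ to $V$ with values in $M^{(r)}$, and let $r'>r$. In $\cT$ we have $o_{\lambda_{r'}}(\delta')=0$ by Lemma \ref{lem:d2}, because $\fm$ is a direct sum. Now suppose that $\cT^\mu$ has a model, and let $d_2$ refer to it. Lemmas \ref{lem:change} and \ref{lem:d2} give
\begin{equation}\label{eq:comp}
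\lambda_{r'}d_2\delta'=\begin{cases}\pm c_r\delta'&\text{if }r'=r+1,\\0&\text{if }r'=r+2.\end{cases}
\end{equation}
The same formula holds for classes in $H^2(I,M_p^{(r)}(U,V))$. This follows from \eqref{eq:surj}, since $d_2(\delta'\alpha)=(d_2\delta')\alpha\pm\delta'd_2\alpha$ and the last term has values in $M^{(r)}$.

Choose linear retractions of the unit maps $k\to H^0\Lambda$ and $k\to H^0\Gamma$. Let $\delta\in H^0(I,M^{(0)}(U,V))$ be the composite
\[
H^*\Lambda\to k\xrightarrow{w}G_0W\to G_0H^0V .
\]
By \eqref{eq:comp}, $d_2\delta=y\pm c_0\delta$ where $y$ has values in $M^{(0)}$. Applying \eqref{eq:comp} to these two terms we find
\[
0=\lambda_2d_2d_2\delta=\pm c_1c_0\delta .
\]
Evaluate at $1\in H^0\Lambda$ and apply the retraction $H^0V\to W$. This gives $c_1c_0w=0$, contrary to Lemma \ref{lem:functors}.
\end{proof}

\subsection{Two fields}\label{sec:fields}
In this subsection and the next, $K=k(x_1,\dots,x_4)$ and $I$ is the product of four copies of the category $\bullet\rightrightarrows\bullet$. Label the two arrows in each factor by $0$ and $1$, and label the identities by $0$. The label in the $j$th factor is a $1$-cocycle $t_j$ on $I$ with values in $\ZZ$. The nerve of $I$ is a $4$-torus, and the $t_j$ form a basis of its first cohomology. Put $\alpha=t_1t_2$ and $\beta=t_3t_4$.

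Let $\cK:I\to\Vect_K$ send every object to $K$ and send $\gamma$ to $x^\gamma=\prod_jx_j^{t_j(\gamma)}$. Let $\cK^\vee$ be the dual contravariant diagram, and let $e=1\in H^0(I,\cK\otimes_K\cK^\vee)$. Dividing the value of a cochain by the monomial of the composite arrow identifies $H^*(I,\cK\otimes_K\cK^\vee)$ with the cohomology of the torus with coefficients in $K$. Hence
\begin{equation}\label{eq:torus}
e\beta\alpha\ne0 .
\end{equation}

Put $\theta_j=x_j\,\partial/\partial x_j$. Choose a basis in every $K$-vector space and apply $\theta_j$ to the entries of matrices. This makes $\theta_j$ into a $k$-linear Hochschild $1$-cocycle on $\Vect_K$ with values in $\Hom_K$. Since $\theta_j(x^\gamma)=t_j(\gamma)x^\gamma$, its restriction along $\cK$ is $et_j$.

\begin{proposition}
There is a gluing of $D^b(K)$ with itself, along the functor $\id\oplus\Sigma\oplus\Sigma^2$, which has no model.
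\end{proposition}
\begin{proof}
Start with the DG-gluing along $\bigoplus_{r=0}^2\Hom_K(a,\Sigma^rb)$. Twist it using $G=H^*$, $\cN=\Hom_K\oplus\Hom_K$, $c=(\theta_1\cup\theta_2,\theta_3\cup\theta_4)$ and \eqref{eq:mu}. Take $U=V=\cK$ and let $\delta_r$ be $e$ in the $r$th summand. Before twisting we have $o(\delta_r)=0$. After twisting, Lemma \ref{lem:change} gives $o(\delta_0)=\pm\delta_1\alpha$ and $o(\delta_1)=\pm\delta_2\beta$. Now use \eqref{eq:torus} and Corollary \ref{cor:crit}.
\end{proof}

\subsection{Proper categories}\label{sec:proper}
We now approximate the preceding example by bimodules which are finite dimensional over $k$. The field $K$ survives only as the target of the homological functor.

\begin{definition}
A small pre-triangulated DG-category $\fb$ is \emph{wild} if there are a discrete diagram $V:I\to H^0\fb$ and a DG-functor $G$ from $\fb$ to complexes of $K$-vector spaces such that $H^{<0}(GV)=0$ and $H^0(GV)$ has $\cK$ as a direct summand. It is \emph{cowild} if the same holds with a contravariant DG-functor and with $\cK^\vee$.
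\end{definition}

\begin{theorem}\label{thm:wild}
Let $\fa$, $\fb$ be proper, with $\fa$ cowild and $\fb$ wild. Then there is a proper gluing of $H^0\fa$ and $H^0\fb$ without a model.
\end{theorem}
\begin{proof}
Let $(U,F)$ be the data for $\fa$ and $(V,G)$ those for $\fb$. Call a DG-bimodule \emph{finite} if it is semi-free on finitely many generators. By properness its values then have finite dimensional total cohomology. Every DG-bimodule has a resolution which is a filtered union of finite ones. Since $I$ has finitely many arrows, the standard complex commutes with filtered colimits.

\emph{Step 1.} Let $C$ be a complex of $K\otimes_kK$-modules with $H^0C=H^{-1}C=K$ and no other cohomology, whose extension class in $\Ext^2_{K\otimes K}(K,K)$ is $\theta_1\cup\theta_2$. Define DG-bimodules
\[
\fe(a,b)=Gb\otimes_KFa,\qquad \fn(a,b)=Gb\otimes_KC\otimes_KFa .
\]
The K\"unneth formula gives a decomposition of graded bimodules
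\begin{equation}\label{eq:kun}
H^*\fn=H^*\fe\oplus\Sigma H^*\fe .
\end{equation}
The $I$-bimodule $H^0\fe(U,V)=H^0(GV)\otimes_KH^0(FU)$ has $\cK\otimes_K\cK^\vee$ as a direct summand. So we may regard $e$ as an element of $H^0(I,H^0\fe(U,V))$, and \eqref{eq:torus} remains valid.

As $GV$ and $FU$ have no negative cohomology, there are maps $\cK\to GV$ and $\cK^\vee\to FU$ in the derived categories of diagrams of $K$-vector spaces. They induce a map
\[
\cK\otimes_KC\otimes_K\cK^\vee\to\fn(U,V)
\]
in the derived category of $kI$-bimodules. The spectral sequence of the source has two rows, each containing a copy of $e$. Its $d_2$ is multiplication by the restriction of $\pm\theta_1\cup\theta_2$, that is, by $\pm\alpha$. Let $\delta_p\in H^0(I,H^{-p}\fn(U,V))$, $p=0,1$, be the images of the two copies of $e$. Under \eqref{eq:kun} they are $(e,0)$ and $(0,e)$, and
\begin{equation}\label{eq:rel}
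d_2\delta_0=\pm\delta_1\alpha,\qquad d_2\delta_1=0 .
\end{equation}
By the remarks on filtered colimits, there is a finite bimodule $\fm_0$ with a map $\fm_0\to\fn$ such that $\delta_0$, $\delta_1$ lift to classes for $\fm_0$ which still satisfy \eqref{eq:rel}. We use the same names for these lifts.

\emph{Step 2.} By \eqref{eq:torus} the class $e\beta\alpha$ pairs non-trivially with some $4$-cycle in the $k$-dual of the standard complex. The terms of this dual complex are finite sums of values of $H^0(\fe^*)$, where $\fe^*$ is the $k$-dual DG-bimodule. So the cycle lifts to a cycle for a finite bimodule $\mathfrak f$ mapping to $\fe^*$. Put $\fm_1=\mathfrak f^*$ and let $\kappa:\fe\to\fm_1$ be the adjoint map. The values of $\fm_1$ have finite dimensional total cohomology, and pairing with the lifted cycle shows that
\begin{equation}\label{eq:nonzero}
\kappa(e)\beta\alpha\ne0\quad\text{in }H^4(I,H^0\fm_1(U,V)).
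\end{equation}

\emph{Step 3.} Let $\cT$ be the DG-gluing along $\fm=\fm_0\oplus\Sigma^2\fm_1$. It is proper by \eqref{eq:dec}. Let $\psi$ be the composite
\[
H^*\fm\to H^*\fm_0\to H^*\fn\to\Sigma H^*\fe ,
\]
where the last map is the projection in \eqref{eq:kun}. Then $\psi\delta_0=0$ and $\psi\delta_1=e$. Apply \S\ref{sec:twistglue} to the homological functor $H^*G$, with $\cS=\Vect_K$, $\cN=\Hom_K$, $c=\theta_3\cup\theta_4$ and
\[
\mu(x,\delta)=\kappa\bigl((x\otimes1)\psi\delta\bigr).
\]
For $\delta\in H^0\fm$ this lies in $H^1\fm_1\subset H^{-1}\fm$, as required. The gluing $\cT^\mu$ has the same morphism spaces as $\cT$, so it is proper. By \eqref{eq:rel} and Lemmas \ref{lem:d2} and \ref{lem:change}, in $\cT^\mu$ we have
\[
o(\delta_0)=\pm\delta_1\alpha,\qquad o(\delta_1)=\pm\kappa(e)\beta .
\]
Hence $\cT^\mu$ has no model, by \eqref{eq:nonzero} and Corollary \ref{cor:crit}.
\end{proof}

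Fix algebra generators $y_1,\dots,y_r$ of the finite dimensional algebra $kI$.

\begin{lemma}\label{lem:wild}
The standard enhancements of the following categories are wild and cowild:
\begin{enumerate}
\item the bounded derived category of finite dimensional representations of the Kronecker quiver with $r+1$ arrows;
\item $D^b(\coh X)$, for $X$ as in Theorem \ref{thm:proper}.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that, both over $k$ and over $K$, we have a fully faithful functor $\sigma$ from finite dimensional contravariant representations of $I$ to the abelian category in question, compatibly with extension of scalars. Put
\begin{align*}
U_i&=\sigma(kI(-,i)),& F(a)&=\RHom(a_K,\sigma\cK^\vee),\\
V_i&=\sigma(kI(i,-)^*),& G(b)&=\RHom(\sigma\cK^\vee,b_K).
\end{align*}
Then $U$ and $V$ are discrete, $FU$ and $GV$ have no negative cohomology, $H^0(FU)=\cK^\vee$ and $H^0(GV)=\cK$. So it suffices to construct $\sigma$. In case (1) we send a module $N$ to the representation with maps $1,y_1,\dots,y_r:N\to N$.

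In case (2) suppose first that there are coherent sheaves $E_0,\dots,E_{r+3}$ with $\End(E_i)=k$ and $\Hom(E_i,E_j)=0$ for $i\ne j$, together with non-zero classes $\xi_i\in\Ext^1(E_i,E_0)$ for $i>0$. These properties persist under field extension. Let $v_1,\dots,v_{r+3}:N\to N\oplus N$ be the maps $(1,0)$, $(0,1)$, $(1,1)$, $(1,y_1),\dots,(1,y_r)$. Define $\sigma N$ as the extension
\[
0\to E_0\otimes(N\oplus N)\to\sigma N\to\bigoplus_{i>0}E_i\otimes N\to0
\]
with class $(\xi_i\otimes v_i)_i$. By orthogonality, a morphism $\sigma N\to\sigma N'$ is the same as a family of linear maps $(g_i)_{i\ge0}$ with $g_0v_i=v'_ig_i$. By the choice of the $v_i$, this is the same as a module homomorphism $N\to N'$.

If $\dim X\ge2$, take for $E_i$ the ideal sheaves of pairwise disjoint sets of two closed points. Then $\mathcal Hom(E_i,E_i)=\mathcal O_X$, and $\mathcal Hom(E_i,E_j)=E_j$ for $i\ne j$. This gives the orthogonality, and also $\Ext^1(E_i,E_0)\supset H^1(X,E_0)\ne0$.

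If $X$ is a curve of genus $\ge2$, choose a finite Galois extension $k'/k$ such that $X_{k'}$ has $r+4$ pairwise non-isomorphic line bundles of degree zero. By Riemann--Roch these can serve as the $E_i$, so we obtain the required data over $k'$. Let $p:X_{k'}\to X$ be the projection. Replace the diagrams by their direct images under $p$, precompose the functors with $p^*$, and restrict scalars to $K$. This gives the data over $k$, because the identity is a direct summand of the exact functor $p^*p_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:proper}]
Combine Theorem \ref{thm:wild} with Lemma \ref{lem:wild}. For the last assertion take both components as in Lemma \ref{lem:wild}(1). Each of them is generated by an exceptional pair.
\end{proof}

\subsection{The functor of Rizzardo and Van den Bergh}\label{sec:sharp}
We return to the notation of the introduction, with $n\ge3$ and $\eta\ne0$. In every characteristic $\HH^n(R,R)$ is the free $R$-module on $\partial_1\cup\dots\cup\partial_n$, and cohomologous cocycles give isomorphic $A_\infty$-algebras. So we may assume that
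\[
\eta(r_1,\dots,r_n)=h\,\partial_1(r_1)\cdots\partial_n(r_n),\qquad 0\ne h\in R .
\]
The same formula defines $K_\eta$. Put $\cB=D(R_\eta)$, and write $T=R_\eta$ and $Y=K_\eta$ for the corresponding objects of $\cB$.

We recall the following from \cite[\S11.2]{RVdB}, where it is proved for any triangulated category with coproducts and a compact generator. Let $S\subset R$ be multiplicatively closed. The objects of $\cB$ on whose cohomology $S$ acts invertibly form a subcategory whose inclusion has a left adjoint $Z\mapsto Z_S$, and $H^*(Z_S)=(H^*Z)_S$. For $S=R\setminus\{0\}$ we have $T_S=Y$. Hence $\Hom^*(Y,Y^{(J)})=K[\varepsilon]^{(J)}$ for every set $J$. The functor \eqref{eq:f} sends a graded vector space $(V^i)_i$ to $\bigoplus_i\Sigma^{-i}V^i\otimes_KY$.

Theorem \ref{thm:sharp} is the combination of Propositions \ref{prop:exist}, \ref{prop:nomodel} and \ref{prop:three} below.

\begin{proposition}\label{prop:exist}
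For $n\ge4$ there is a $k$-linear gluing along $f$.
\end{proposition}
\begin{proof}
Let $P=K\oplus Kt$ be the square-zero extension of $K$ with product
\[
(a+a't)(b+b't)=ab+\bigl(ab'+a'b+\partial_1(a)\partial_2(b)\bigr)t ,
\]
and let $\tau:P\to K$ be the coefficient of $t$. The pullback of $\partial_1\cup\partial_2$ to $P$ is $-d\tau$. So the pullback of $\eta$ is $-d\zeta$, where $\zeta=h\tau\cup\partial_3\cup\dots\cup\partial_n$. Hence the projection $P\to K$ and the higher component $\pm\varepsilon\zeta$ form an $A_\infty$-morphism $P\to K_\eta$. It makes $Y$ into a $P$-$R_\eta$-bimodule. We obtain a coproduct preserving functor $\Phi:D(P)\to\cB$, with a DG-lift, which sends $P$ to $Y$ and induces $P\to K$ on endomorphisms.

Let $\cD=\langle D(P),\cB\rangle$ be the DG-gluing along $\Phi$, and let $q:\cD\to D(P)$ be the exact functor $X\mapsto\Sigma a_X$. Let $\cP$ be the category of free $P$-modules and let $\cN$ be the ideal of matrices with entries in $Kt$, so that $\cS=\cP/\cN$ is equivalent to $\Vect_K$. Cohomology identifies the coproducts of shifts of $P$ in $D(P)$ with $\cP^\ZZ$. Let $\cE\subset\cD$ be the full subcategory of objects which $q$ sends to such coproducts.

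Call a triangle in $\cE$ admissible if it is distinguished in $\cD$. Its image under $q$ is split, as one sees by applying $-\otimes^L_PK$ and Lemma \ref{lem:basic}(1). Conditions (a) and (b) of Proposition \ref{prop:quot} are inherited from $\cD$. So is (c): since projective $P$-modules are free, the cone of a regular morphism in $\cP^\ZZ$ lies in $\cP^\ZZ$.

It remains to construct $\cJ$. For $a\in D(P)$ complete the canonical map $a\to\Phi a$ to a distinguished triangle
\[
ra\to a\to\Phi a\to\Sigma ra .
\]
Then $\cD(ra,\cB)=0$, so $\cD(ra,X)=\Hom(a,qX)$. Thus $r$ is an exact functor, left adjoint to $q$. We have natural maps $rqX\to X\to qX$, and $q$ sends both to the identity. For free modules $V,V'$ there is an exact sequence
\[
\cB(\Phi V,\Sigma^{-1}\Phi V')\to\cD(V,rV')\to\cP(V,V')\xrightarrow{\Phi}\cB(\Phi V,\Phi V').
\]
The first term is zero because $|\varepsilon|\le-2$. This is where $n\ge4$ is used. As $\Phi$ kills $\cN$, every $x\in\cN(V,V')$ has a unique lift $s(x):V\to rV'$.

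For $a=\bigoplus_i\Sigma^{-i}V^i$, $a'=\bigoplus_i\Sigma^{-i}V'^i$ and $x\in\cN^\ZZ(a,a')$, let $s(x):a\to ra'$ have the components
\[
\Sigma^{-i}V^i\xrightarrow{\Sigma^{-i}s(x^i)}r\Sigma^{-i}V'^i\to ra' .
\]
This makes sense by Lemma \ref{lem:coprod}. By the uniqueness of the lifts, $s$ is linear, natural for morphisms in $\cP^\ZZ$, and compatible with $\Sigma$. Therefore the composites
\[
X\to qX\xrightarrow{s(x)}rqX'\to X',\qquad x\in\cN^\ZZ(qX,qX'),
\]
form an ideal $\cJ=\Sigma\cJ$ in $\cE$, and $q$ sends such a composite to $x$. By Proposition \ref{prop:quot} the category $\cE/\cJ$ is triangulated.

The quotient does not affect morphisms from or to $\cB$, and it turns $\cP^\ZZ$ into $\cS^\ZZ\cong D(K)$. Both inclusions are exact; for $D(K)$ this follows from Lemma \ref{lem:lift}(1), as contractible triangles are distinguished. The triangles \eqref{eq:dec} are admissible. So $\cE/\cJ$ is a gluing, and it is along the functor induced by $\Phi$ on $\cS^\ZZ$, which is $f$.
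\end{proof}

\begin{lemma}\label{lem:nonreal}
Let $0\ne g\in R$ and let $m>\deg(gh)$ be an integer which is invertible in $k$. Put $y_i=x_i^m-1$ and $N=R[g^{-1}]/(y_1,\dots,y_n)$. Then the graded $R[\varepsilon]$-module $N[\varepsilon]$ is not the cohomology of an object of $\cB$.
\end{lemma}
\begin{proof}
Otherwise $N[\varepsilon]$ is a minimal $A_\infty$-module over $R_\eta$. For degree reasons $m_j(z,r_1,\dots,r_{j-1})$, with $z\in N$ and $r_i\in R$, vanishes unless $j=2$ or $j=n$. The $A_\infty$-relation for $(z,r_1,\dots,r_n)$ therefore reads
\begin{multline*}
z\,\varepsilon\eta(r_1,\dots,r_n)=\pm m_n(zr_1,r_2,\dots,r_n)\pm m_n(z,r_1,\dots,r_{n-1})r_n\\
+\sum_i\pm m_n(z,r_1,\dots,r_ir_{i+1},\dots,r_n).
\end{multline*}
Put $z=1$ and take the alternating sum over all permutations of $(y_1,\dots,y_n)$. The right-hand side gives zero, since the $y_i$ commute and annihilate $N$. Hence $h\prod_imx_i^{m-1}=0$ in $N$. The ring $R/(y_1,\dots,y_n)$ is reduced and the $x_i$ are units in it, so $gh\in(y_1,\dots,y_n)$. This is impossible because $\deg(gh)<m$.
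\end{proof}

In the next two proofs $\cT$ is any gluing along $f$, not necessarily $k$-linear. We write $A$ for the object $K$ of $D(K)\subset\cT$. The inclusion of $\cB$ has an exact left adjoint $L$, whose restriction to $D(K)$ is $f$. In particular $LA=Y$.

\begin{proposition}\label{prop:nomodel}
For $n\ge4$ no gluing along $f$ has a model.
\end{proposition}
\begin{proof}
Let $\bC$ be a model of $\cT$. We use the obstruction theory of \cite{DKS} in the following form. Suppose that the components of the endomorphism space of an object are Eilenberg--MacLane spaces of type $(\pi,j)$ with $j\ge2$. Then an action of a monoid $\Pi$ on this object in the homotopy category lifts to a functor $B\Pi\to\bC$ if and only if the pullback of the $k$-invariant to $H^{j+2}(B\Pi,\pi)$ vanishes. This class is natural for functors of $\infty$-categories.

Let $\Pi=\NN^n$ act on $A$, $T$ and $Y$ through $x_1,\dots,x_n$. The endomorphism space of $A$ is discrete, so the action on $A$ lifts. The functor $L$ and the localization functor are left adjoints of full inclusions, so they lift to $\bC$. Applying $L$, we see that the action on $Y$ lifts. Applying localization, we see that the obstruction for $T$ lies in the kernel of $H^n(B\Pi,R)\to H^n(B\Pi,K)$. These groups are the Hochschild cohomology of $\ZZ[x_1,\dots,x_n]$ with symmetric coefficients, and the Koszul resolution identifies the map with the inclusion $R\subset K$. Hence the action on $T$ lifts.

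Now $x_1$ is an endomorphism of $T$ in the stable $\infty$-category $\Fun(B\NN^{n-1},\bC)$. With $g=1$ and $m$ as in Lemma \ref{lem:nonreal}, take the cofibre of $y_1=x_1^m-1$ there, and continue in the same way with $y_2,\dots,y_n$. Since the $y_i$ form a regular sequence, we arrive at an object of $\cB$ with cohomology $N[\varepsilon]$. This contradicts Lemma \ref{lem:nonreal}.
\end{proof}

\begin{proposition}\label{prop:three}
For $n=3$ there is no gluing along $f$.
\end{proposition}
\begin{proof}
Suppose that $\cT$ is such a gluing. Complete the canonical maps $A\to Y$ and $T\to Y$ to a distinguished triangle
\[
Q\to A\oplus T\to Y\to\Sigma Q .
\]
Applying $L$ gives $LQ=T$. Since $\cT(\cB,A)=0$, we also have $\Hom^*(Q,A)=\Hom^*(A,A)=K$. So there is a long exact sequence
\[
\cdots\to\Hom^*(Q,Q)\to K\oplus R[\varepsilon]\to K[\varepsilon]\to\Hom^{*+1}(Q,Q)\to\cdots
\]
in which the middle map is given, up to sign, by the two inclusions. As $|\varepsilon|=-1$, we obtain $\Hom(\Sigma Q,Q)=0$ and an exact sequence
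\[
0\to K/R\to\End(Q)\xrightarrow{L}R\to0 .
\]
Here $\End(Q)$ acts on the right of the ideal $K/R$ through the natural action of $R$. So for $0\neq g\in R$ the elements of $K/R$ which are killed on the right by $g$ form a two-sided ideal $J_g$ of $\End(Q)$. Any finite subset of $K/R$ lies in some $J_g$.

We write a tilde for a chosen lift to $\End(Q)$. Choose $g\neq0$ such that $\tilde x_1,\tilde x_2,\tilde x_3$ commute modulo $J_g$. Then choose $g'\neq0$ such that $\tilde x_1,\tilde x_2,\tilde x_3,\tilde g$ commute modulo $J_{g'}$. Finally choose $m>\deg(gg'h)$, invertible in $k$. Let $e_1,e_2,e_3$ be the matrices of the Koszul complex on three elements, evaluated on the $\tilde x_i^m-1$. The entries of $e_1e_2$ lie in $J_g$, and those of $e_2\tilde ge_3$ lie in $J_{g'}$. Hence
\begin{equation}\label{eq:koszul}
Q\xrightarrow{\ e_3\tilde g'\ }Q^3\xrightarrow{\ e_2\tilde g\ }Q^3\xrightarrow{\ e_1\ }Q
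\end{equation}
is a complex in $\cT$.

Let $Z_1$ be the cone of the first map. The second map extends to $Z_1\to Q^3$; let $Z_2$ be the cone of this extension. The composite $Z_1\to Q^3\to Q$ factors through a map $\Sigma Q\to Q$, so it is zero. Therefore $e_1$ extends to $Z_2\to Q$. Put $Z_3=\cone(Z_2\to Q)$.

The homological functor $H^*(L-)[(gg')^{-1}]$ turns \eqref{eq:koszul} into a resolution of $N[\varepsilon]$, where $N=R[(gg')^{-1}]/(y_1,y_2,y_3)$. So it sends the three triangles defining $Z_1,Z_2,Z_3$ to short exact sequences, and it sends $Z_3$ to $N[\varepsilon]$. The localization of $LZ_3$ at the powers of $gg'$ thus has cohomology $N[\varepsilon]$. This contradicts Lemma \ref{lem:nonreal}.
\end{proof}

\end{document}
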